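# Estimating Diameters of Sphere Quotients by Moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact group of orthogonal transformations whose largest orbits have codimension $c$. We prove that the quotient of the unit sphere by $G$ has diameter at least $\pi/2-O(c^{-1/4})$, and that the exponent is optimal. Thus the diameter of an irreducible quotient tends to $\pi/2$ as its dimension grows, as conjectured by Dunbar, Greenwald, McGowan and Searle. We also show that every orbit on the sphere lies within $O(1/\sqrt{\log 2c})$ of a hyperplane, which extends a theorem of Green from finite to compact groups, and we prove the conjecture of Sah, Sawhney and Zhao on the cylindrical width of finite orbits. The main tool is Barvinok's bound for the maximum of a matrix element in terms of its moments.

## Introduction

A basic question about a group of isometries of a sphere is how evenly one orbit can fill the sphere. Some groups are transitive, and some come close. One expects, however, that an orbit space of large dimension contains two orbits that are nearly orthogonal to each other. The angle between two orbits is determined by the maximum of a matrix element of the group. That maximum is hard to find, while the moments of a random matrix element do not depend on the group at all. In this paper we pass from the moments to the maximum and obtain bounds of the right order for all compact groups. We treat two problems: in the first we may choose both orbits, and in the second one of them is given.

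### (1.1) The general setting

Let $V$ be a real Euclidean space of dimension $N\ge2$ with unit sphere $\mathbb S$, and let $G\subset O(V)$ be a closed subgroup. The distance in $\mathbb S/G$ is given by
$$\cos \operatorname{dist}(Gv,Gw)=\max_{g\in G}\langle gv,w\rangle .$$
The *cohomogeneity* of the action is
$$c=N-\max_{v\in V}\dim Gv .$$
Thus $\mathbb S/G$ has dimension $c-1$, and $c=N$ if $G$ is finite. A reducible action has $\operatorname{diam}\mathbb S/G\ge\pi/2$. An irreducible one has $\operatorname{diam}\mathbb S/G\le\pi/2$, since its matrix elements have mean zero.

We write $a\lesssim b$ if $a\le\gamma b$ for an absolute constant $\gamma$.

For non-transitive actions, Greenwald [9] bounded the diameter from below in terms of $N$. Gorodski, Lange, Lytchak and Mendes [7] proved a positive lower bound independent of $N$. Dunbar, Greenwald, McGowan and Searle [5] conjectured that the diameter increases with the cohomogeneity and, for irreducible actions, approaches $\pi/2$. For finite groups, Green [8] obtained the lower bound $\pi/2-O(1/\sqrt{\log N})$. Our first result establishes the limit for all compact groups, with the optimal rate.

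**(1.2) Theorem.** *Let $G\subset O(V)$ be a compact group of cohomogeneity $c$. Then there are unit vectors $v,w\in V$ such that*
$$\max_{g\in G}|\langle gv,w\rangle|\lesssim c^{-1/4}.$$
*If $G$ is finite, the right-hand side can be replaced by $N^{-1/2}\log N$.*

**(1.3) Corollary.** *If $G$ acts irreducibly, then*
$$0\le \frac\pi2-\operatorname{diam}\mathbb S/G\lesssim c^{-1/4}.$$

The order $c^{-1/4}$ is attained, even by connected groups, see Example 4.2. The bound for finite groups is optimal up to the logarithm, see Remark 4.3.

Next, we prescribe one of the orbits.

**(1.4) Theorem.** *Let $G\subset O(V)$ be a compact group of cohomogeneity $c$. Then for every unit vector $v$ there is a unit vector $w$ such that*
$$\max_{g\in G}|\langle gv,w\rangle|\lesssim\frac1{\sqrt{\log 2c}}.$$

For finite groups this is the main theorem of [8]. For such groups, one can replace $w$ by a large subspace $E$. We denote the orthogonal projection onto $E$ by $P_E$.

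**(1.5) Theorem.** *Let $G$ be a finite group of linear isometries of a real or complex space $V$ of dimension $N$, and let $1\le s\le N$. Then for every unit vector $v$ there is an $s$-dimensional subspace $E$ such that*
$$\max_{g\in G}\|P_Egv\|\lesssim\frac1{\sqrt{\log(2N/s)}}.$$

Sah, Sawhney and Zhao [12] proved this for $s\le N/(\log N)^{\gamma}$, with an absolute constant $\gamma$, and conjectured it for all $s$. Both Theorems 1.4 and 1.5 are sharp up to the constant, see Example 5.6.

### (1.6) Tensor powers

For a set $X$ of vectors, let
$$D_k(X)=\dim\operatorname{span}\{x^{\otimes k}:x\in X\}.$$
Barvinok [2] showed that the maximum of a linear function on an orbit $X$ exceeds its $L^{2k}$ norm by a factor of at most $D_k(X)^{1/2k}$. He also pointed out that special orbits can have a much smaller $D_k$ than generic ones. If $D_k(X)\le e^{O(k)}$, it follows that a random unit vector has inner products $O(\sqrt{k/N})$ with all points of $X$. We prove Theorem 1.2 by showing that every irreducible group has such an orbit with $k\lesssim N/\sqrt c$. The dimensions $D_k$ behave simply under unions and tensor products, so they can be followed through the structure theory of the group with no logarithmic loss.

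Several other ingredients come from earlier work. Averaging Barvinok's inequality over the linear function appears in [3]. Reduction to primitive groups and tensor factors is classical, cf. [1] and [4], and is used for these problems in [8] and [7]. The exceptional role of multiples of standard representations is recognized in [7]. Random test vectors at dyadic scales come from [8], and their subspace version from [12]. Like [8], we depend on the classification of finite simple groups, which enters through Section 3.3. We do not compute the constants, and we do not address monotonicity of the diameter in $c$.

Section 2 contains the moment bounds and Section 3 the group theory. We prove Theorem 1.2 in Section 4, and Theorems 1.4 and 1.5 in Section 5.

## 2. Moment Bounds

From now on, spaces are complex Hermitian unless stated otherwise. Scalar products are linear in the first argument. Cohomogeneity always refers to the underlying real space.

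We begin with the complex form of Corollary 1.4 of [2].

**(2.1) Lemma.** *Let a compact group $G$ with Haar probability measure $dg$ act unitarily in $V$, let $v\in V$, and let $\ell$ be a linear function on $V$. Then*
$$\max_{g\in G}|\ell(gv)|^{2k}\le D_k(Gv)\int_G|\ell(gv)|^{2k}\,dg .$$

*Proof.* The functions $g\mapsto\Lambda\big((gv)^{\otimes k}\big)$, with $\Lambda$ linear, form a space of dimension $D_k(Gv)$ that is invariant under left translations. Let $(h_i)$ be an orthonormal basis of this space. Then $\sum|h_i|^2$ is invariant, hence constant, hence equal to $D_k(Gv)$. Expand $\ell(gv)^k$ in this basis and apply the Cauchy–Schwarz inequality. ∎

It is convenient to describe the growth of $D_k$ by one number. The *complexity* $\kappa(X)$ of a set $X$ is the least $\kappa\ge1$ such that
$$\log D_k(X)\le\kappa+\sqrt{\kappa k}\qquad\text{for all }k\ge1 .$$
It does not increase when we pass to a subset, apply a linear or conjugate-linear map, or multiply the points by scalars.

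**(2.2) Lemma.**

1. *If $X\subset\mathbb C^n$, then $\kappa(X)\le4n$.*
2. *We have $\kappa(X_1\cup\dots\cup X_p)\le\max_i\kappa(X_i)+\log p$. In particular, a union of $p$ lines has complexity at most $1+\log p$.*
3. *For $X\otimes Y=\{x\otimes y:x\in X,\ y\in Y\}$, we have $\sqrt{\kappa(X\otimes Y)}\le\sqrt{\kappa(X)}+\sqrt{\kappa(Y)}$.*

*Proof.* For Part 1,
$$D_k(X)\le\binom{n+k}{k}=\sum_j\binom nj\binom kj\le\sum_j\frac{(nk)^j}{(j!)^2}\le e^{2\sqrt{nk}} .$$
Parts 2 and 3 follow from $D_k(\bigcup X_i)\le\sum D_k(X_i)$ and $D_k(X\otimes Y)\le D_k(X)D_k(Y)$. ∎

Now we average over the linear function.

**(2.3) Lemma.** *Let $X_1,\dots,X_p$ be sets of unit vectors in $\mathbb C^N$, each of which is an orbit of some compact unitary group and has complexity at most $K$. Let $X$ be their union, and let $E$ be a uniformly random subspace of dimension $s$. Then*
$$\mathbf E\max_{x\in X}\|P_Ex\|^2\lesssim\frac{K+s+\log p}{N}.$$

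*Proof.* Let $E$ be the image of a Haar random isometric embedding $J:\mathbb C^s\to\mathbb C^N$. The formula $\ell(x\otimes u)=\langle x,J\bar u\rangle$ defines a linear function on $\mathbb C^N\otimes\mathbb C^s$, and
$$\|P_Ex\|=\max_{\|u\|=1}|\ell(x\otimes u)| .$$
If $X_i$ is an orbit of $G_i$, then the vectors $x\otimes u$ with $x\in X_i$ and $\|u\|=1$ form an orbit of $G_i\times U(s)$. By Lemma 2.2, its complexity is at most $K'=2K+8s$.

For fixed $x$ and $u$, the vector $J\bar u$ is uniform on the sphere, so
$$\mathbf E|\ell(x\otimes u)|^{2k}=\binom{N+k-1}{k}^{-1}\le\Big(\frac kN\Big)^k .$$
Apply Lemma 2.1 to each of the $p$ orbits and add. With $k=\lceil K'+\log p\rceil$, we get
$$\mathbf E\max_{x\in X}\|P_Ex\|^{2k}\le p\,e^{K'+\sqrt{K'k}}\Big(\frac kN\Big)^k\le\Big(\frac{e^2k}{N}\Big)^k .$$
Jensen's inequality finishes the proof. ∎

**(2.4) Remark.** Let $V=V'\oplus V''$ be a sum of real invariant subspaces. For $x\in V'$ and $y\in V''$, the dimension of $G(x+y)$ lies between $\dim Gx$ and $\dim Gx+\dim_{\mathbb R}V''$. Hence the cohomogeneities satisfy
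$$c(V')\le c(V)\le c(V')+\dim_{\mathbb R}V''.$$
Also, the cohomogeneity depends only on the Lie algebra of $G$, and it does not decrease when we pass to a subalgebra.

## 3. Primitive Groups

### (3.1) Blocks and basic groups

A *block system* for a compact group $G\subset U(V)$ is a decomposition $V=V_1\oplus\dots\oplus V_m$ into non-zero orthogonal subspaces that are permuted by $G$, not necessarily transitively. The group is *primitive* if every block system has $m=1$.

In a block system with the largest possible $m$, the stabilizer of each block $V_i$ induces a primitive group $H_i$ on it. Indeed, a block system for $H_i$ could be transported by $G$ to refine the given one.

For $H\subset U(W)$, let $\bar H$ be its image in $PU(W)$. Let $\dim W\ge2$, and let $L\subset U(W)$ be a closed irreducible subgroup containing the scalars. Suppose that $\bar L$ is of one of three types:

- (a) a finite elementary abelian group;
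- (b) a finite non-abelian simple group;
- (c) a connected simple compact Lie group with trivial center.

We call the normalizer $A$ of $L$ in $U(W)$ a *basic group* of the corresponding type.

**(3.2) Lemma.** *Let $H\subset U(V)$ be primitive. Then $V=W_1\otimes\dots\otimes W_t$, and there are basic groups $A_j\subset U(W_j)$ with the following properties.*

1. *The group $H$ permutes the subalgebras $\operatorname{End}(W_j)$ of $\operatorname{End}(V)$ by conjugation.*
2. *The stabilizer of $\operatorname{End}(W_j)$ in $H$ lies in $A_j\otimes U(M_j)$, where $M_j$ is the product of the other factors. Its image in $PU(W_j)$ contains $\bar L_j$, where $L_j$ is the group defining $A_j$.*

*Proof.* We use induction on $\dim V$, with $t=0$ if $\dim V=1$. We may assume that $H$ contains the scalars. Let $\bar L$ be a minimal non-trivial closed normal subgroup of $\bar H$, and let $L$ be its preimage in $H$.

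The isotypic components of $L$ form a block system for $H$. Hence $V=W\otimes M$, where $L$ acts irreducibly on $W$ and trivially on $M$. Here $\dim W\ge2$, because $L$ is not scalar. Since $H$ normalizes the span $\operatorname{End}(W)$ of $L$, its elements have the form $a\otimes b$ with $a$ and $b$ unitary. The operators $a$ that occur form a compact group, and so do the operators $b$. Both groups are primitive, since a block system for either gives one for $H$. If $\dim M>1$, we apply the induction hypothesis to both and take the product of the two decompositions.

Suppose that $\dim M=1$. By minimality, $\bar L$ has no proper non-trivial closed characteristic subgroup. So it is finite or connected. If it is connected, then it is not a torus, and its center is trivial. Therefore either $\bar L$ is elementary abelian, and we take $t=1$, or $\bar L=\Gamma_1\times\dots\times\Gamma_t$ with factors of type (b) or (c) that are permuted by $H$.

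In the second case, let $L_j$ be the preimage of $\Gamma_j$. For $i\ne j$, the commutator $L_i\times L_j\to U(1)$ is multiplicative in each argument and factors through perfect groups, so it is trivial. Thus the $L_j$ commute, and $V=W_1\otimes\dots\otimes W_t$ with $L_j$ spanning $\operatorname{End}(W_j)$. The stabilizer of $\operatorname{End}(W_j)$ contains and normalizes $L_j$, as required. ∎

### (3.3) Representations of simple groups

We use the following known facts.

**(F1)** Let $\Gamma$ be a finite non-abelian simple group that is not alternating. If $\Gamma$ has an irreducible projective complex representation of dimension $n\ge2$, then $\log|\operatorname{Aut}\Gamma|\lesssim\log^2n$.

This follows from the classification and the bounds of Landazuri and Seitz [10]. For a group of Lie type of rank $r$ over $\mathbb F_q$, we have $\log n\gtrsim r\log q$, while $\log|\operatorname{Aut}\Gamma|\lesssim r^2\log q$.

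**(F2)** Let $q$ be sufficiently large. Then $\operatorname{Aut}\operatorname{Alt}(q)=\operatorname{Sym}(q)$. An irreducible projective representation of $\operatorname{Alt}(q)$ that does not lift to a linear one has dimension at least $2^{q/4}$ [13]. A non-trivial irreducible linear representation has dimension at least $q^2/4$, unless it is the standard one on the vectors in $\mathbb C^q$ with coordinate sum zero [11].

A simple compact Lie group of large rank $r$ is locally isomorphic to $SU(q)$, $SO(q)$ or $Sp(q/2)$, with standard representation $T=\mathbb C^q$ and $r\le q\le2r+1$. Each fundamental weight is either a spin weight or the highest weight of $\Lambda^jT$ or $\Lambda^jT^*$, with $j\le q/2$. We give it *level* $\infty$ or $j$ respectively, and extend the level additively to dominant weights. A representation of finite level $l$ is realized in a tensor product of $l$ factors $T$ or $T^*$. There it is generated by a tensor product of wedge products of basis vectors.

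**(F3)** For fixed $l$ and large $r$, an irreducible representation of level at least $l$ has dimension at least $\gamma_lr^l$, where $\gamma_l>0$ depends only on $l$.

This is a consequence of Weyl's dimension formula, see [6]. The dimension increases with each coefficient of the highest weight. A fundamental weight of level at least $l$ has a Weyl orbit of the required size. This leaves finitely many families, of levels between $l$ and $2l$, and in each family the dimension is a polynomial in $q$ whose degree is the level.

We fix an absolute threshold for "large rank" so that (F3) holds for $l\le5$ and every representation of level at least $2$ has dimension greater than $q$. We call a basic group *classical* if it is of type (c), of large rank and of level $1$. In that case $W=T$ or $T^*$, and the Lie algebra of $\bar L$ has no non-trivial representation of smaller dimension.

**(3.4) Lemma.** *Let $A\subset U(W)$ be a basic group that is not classical, and let $n=\dim W$.*

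1. *There is a unit vector $v$ with $\kappa(Av)\lesssim\sqrt n$. For types (a) and (b), there is one with $\kappa(Av)\lesssim\log^2n$.*
2. *Every vector $v$ satisfies $\kappa(Av)\lesssim n^{3/4}$, except possibly for the standard representation of $\operatorname{Alt}(q)$ with $q$ large, and for representations of level $2$ in large rank.*

*Proof.* By Schur's lemma, the kernel of $\bar A\to\operatorname{Aut}\bar L$ embeds in $\operatorname{Hom}(\bar L,U(1))$. For types (b) and (c), the kernel is therefore trivial.

*Type (a).* A non-scalar element of $L$ is conjugate to a different scalar multiple of itself, so it has trace zero. Hence representatives of the elements of $\bar L$ are orthogonal in $\operatorname{End}(W)$, and $|\bar L|\le n^2$. It follows that $\log|\bar A|\lesssim\log^2n$. Lemma 2.2 gives both parts.

*Type (b).* By (F1) and (F2), we again have $\log|\bar A|\lesssim\log^2n$, unless $W$ is a linear representation of $\operatorname{Alt}(q)$ with $q$ large. Suppose that it is. If $W$ is not standard, then $\log q!\lesssim\sqrt n\log n$, which proves Part 2.

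For Part 1, let $W$ be a constituent of the restriction of the Specht module $S^\lambda$, so that $\dim S^\lambda\le2n$. Choose a cell $(i,j)$ of $\lambda$ with the largest $i+j$. Transposing $\lambda$ does not change the restriction, so we may assume that $j\ge i$. In particular, $j\ge2$. Put $u=q-\lambda_1$. Then
$$u\ge(i-1)j\ge2(i-1).$$
The diagram has $i+j-1$ non-empty antidiagonals. Filling them one after another, each in any order, produces standard tableaux. Since $a!\ge2^{a-1}$, we get
$$\dim S^\lambda\ge2^{\,q-(i+j-1)}\ge2^{\,u-(i-1)}\ge2^{u/2}.$$
Hence $u\lesssim\log n$.

By the branching rule, $S^\lambda$ contains a non-zero vector fixed by $\operatorname{Sym}(\lambda_1)$. If $S^\lambda$ splits over $\operatorname{Alt}(q)$, the transposition $(1\,2)$ exchanges the two summands, so this vector has a non-zero component in each. Thus $W$ contains a unit vector $v$ fixed by $\operatorname{Alt}(\lambda_1)$. The set $Av$ lies on at most $2q^u$ lines. Since $q\le n+1$, we obtain $\kappa(Av)\lesssim\log^2n$.

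*Type (c).* Here $[A:L]\le6$, so it suffices to bound $\kappa(Lv)$. Let $r$ be the rank and $\delta$ the dimension of $\bar L$. Then $\delta\lesssim r^2$ and $\delta\le n^2$.

The span of the vectors $(gv)^{\otimes k}$ is a cyclic submodule of $W^{\otimes k}$. So it contains each irreducible module $V_\nu$ at most $\dim V_\nu$ times. Every weight $\nu$ of $W^{\otimes k}$ satisfies $|\langle\nu,\beta^\vee\rangle|\le kn$ for every root $\beta$. Hence at most $(1+kn)^r$ dominant weights occur, and Weyl's formula gives $\dim V_\nu\le(1+kn)^{(\delta-r)/2}$ for each of them. Therefore
$$\log D_k(Lv)\le\delta\log(1+kn)\le\delta\log(n\delta)+\delta\log(1+k/\delta)\le3\delta\log n+\sqrt{\delta k}.$$
Thus $\kappa(Lv)\lesssim r^2\log n$ for every $v$. By (F3), this proves Part 2. It also proves Part 1 if the rank is bounded or the level is at least $5$.

It remains to prove Part 1 for levels $l=2,3,4$ in large rank. Let $v$ be a highest weight vector. It is the image of a decomposable tensor with $l$ factors under an equivariant linear map. So $Lv$ lies in a linear image of the set of decomposable tensors. Lemma 2.2 and (F3) give $\kappa(Lv)\lesssim q\lesssim\sqrt n$. ∎

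### (3.5) Classical blocks

Let $H$ be primitive on a space of dimension $d$. Fix a decomposition as in Lemma 3.2, and order the dimensions $n_j=\dim W_j$ so that $n_1\ge\dots\ge n_t\ge2$. Then $t\le\log_2d$, and $H$ has a subgroup $H'\subset A_1\otimes\dots\otimes A_t$ of index at most $t!$. Note that $\log t!\lesssim\log^22d$.

We call $H$, and the block on which it acts, *classical* if $A_1$ is classical and $n_1>\sqrt d$. The *size* of such a block is $n=n_1$. Its *multiplicity* is $\mu=d/n<n$.

The next lemma shows that classical blocks contribute to the cohomogeneity only through their multiplicities.

**(3.6) Lemma.** *Let $V=V_1\oplus\dots\oplus V_m$ be a block system for $G$ with all $H_i$ primitive. Let $I$ be a set of classical blocks in which every size exceeds every multiplicity $\mu_i$. Then*
$$c\le2\sum_{i\notin I}\dim V_i+5\Big(\sum_{i\in I}\mu_i\Big)^2 .$$

*Proof.* For $i\in I$, write $V_i=W\otimes M$, where $W$ is the largest factor. The identity component of $G$ preserves $V_i$ and this factorization. By Lemma 3.2, the Lie algebra $\mathfrak g$ of $G$ maps onto the simple Lie algebra of $\bar L\subset PU(W)$. Hence some simple ideal $\mathfrak s_i$ of $\mathfrak g$ maps onto it isomorphically. This ideal acts trivially on $M$, because $\dim M<\dim W$.

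Let $i,j\in I$ with $\mathfrak s_i\ne\mathfrak s_j$. The two ideals commute, so $\mathfrak s_i$ acts on $V_j$ through the multiplicity space. That space has dimension less than the size of $V_i$, so the action is trivial. Consequently, $\bigoplus_{i\in I}V_i$ splits into summands, one for each distinct ideal, and each ideal acts only on its own summand.

As a real representation, such a summand consists of some number $\mu$ of copies of $\mathbb C^n$, acted on by $SO(n)$, $SU(n)$ or $Sp(n/2)$. The orbits of $O(n)$, $U(n)$ and $Sp(n/2)$ are determined by real, complex and quaternionic Gram matrices respectively. In each case there are at most $4\mu^2$ real parameters. Passing from $U(n)$ to $SU(n)$ adds at most one. So the summand has cohomogeneity at most $5\mu^2$. Adding over the summands and using Remark 2.4, we obtain the bound. ∎

## 4. Applications to the Diameter

In this section we find an orbit of small complexity and deduce Theorem 1.2.

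**(4.1) Proposition.** *Let $G\subset U(V)$ be an irreducible compact group of cohomogeneity $c$, and let $N=\dim_{\mathbb C}V$. Then there is a unit vector $v$ with*
$$\kappa(Gv)\lesssim N/\sqrt c .$$
*If $G$ is finite, there is one with $\kappa(Gv)\lesssim\log^22N$.*

*Proof.* Take a block system with the largest number $m$ of blocks. By irreducibility, $G$ permutes the blocks transitively, so they have a common dimension $d=N/m$. Decompose $V_1=W_1\otimes\dots\otimes W_t$ as in Section 3.5, and transport this decomposition to the other blocks.

Let $v=v_1\otimes\dots\otimes v_t\in V_1$. Here $v_j$ is given by Part 1 of Lemma 3.4 if $A_j$ is not classical, and is any unit vector otherwise. The orbit $Gv$ is a union of at most $m\,t!$ isometric images of $H'v$, and $H'v\subset A_1v_1\otimes\dots\otimes A_tv_t$. By Lemma 2.2,
$$\kappa(Gv)\le\log m+\log t!+\Big(\sum_{j=1}^t\sqrt{\kappa(A_jv_j)}\Big)^2. \tag{4.1.1}$$

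If $G$ is finite, no factor has type (c). The sum in (4.1.1) is then $\lesssim\sum_j\log n_j=\log d$, which proves the second assertion.

Now let $G$ be arbitrary. At most three of the numbers $n_j$ exceed $d^{1/4}$, so
$$\sum_j\sqrt{\min(n_j,\sqrt d)}\le3d^{1/4}+d^{1/8}\log_2d\lesssim d^{1/4}. \tag{4.1.2}$$

Suppose that the blocks are not classical. If $n_j\le\sqrt d$, then $\kappa(A_jv_j)\le4n_j$. If $n_j>\sqrt d$, then $j=1$ and $A_1$ is not classical, so $\kappa(A_1v_1)\lesssim\sqrt d$. In both cases $\kappa(A_jv_j)\lesssim\min(n_j,\sqrt d)$. From (4.1.1) and (4.1.2) we get $\kappa(Gv)\lesssim\sqrt N$. This suffices, since $c\le2N$.

Suppose that the blocks are classical, of size $n$. The first term of the sum in (4.1.1) is at most $2\sqrt n$, and the other terms are bounded as before. Thus $\kappa(Gv)\lesssim n+\sqrt N$. Lemma 3.6, applied to all the blocks, gives $c\le5(N/n)^2$. Hence $n\lesssim N/\sqrt c$, and the proposition follows. ∎

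*Proof of Theorem 1.2.* If the real space $V$ is reducible, take $v$ and $w$ in orthogonal invariant subspaces.

Otherwise, let $U$ be an irreducible complex constituent of the complexification $V_{\mathbb C}$. As a real representation, $U$ contains $V$. By Remark 2.4, its cohomogeneity is at least $c$. Proposition 4.1 provides a unit vector $x\in U$ with $\kappa(Gx)\le K$, where $K\lesssim N/\sqrt c$ in general and $K\lesssim\log^2N$ for finite $G$. The conjugate orbit $G\bar x$ has the same complexity.

By Lemma 2.3 with $s=1$ and $p=2$, there is a unit vector $y\in V_{\mathbb C}$ such that
$$|\langle gx,y\rangle|\le\epsilon,\qquad|\langle g\bar x,y\rangle|\le\epsilon\qquad\text{for all }g\in G,$$
where $\epsilon\lesssim\sqrt{K/N}$. Let $a$ be the longer of $\operatorname{Re}x$ and $\operatorname{Im}x$, and let $b$ be the longer of $\operatorname{Re}y$ and $\operatorname{Im}y$. Since $ga$ is real,
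$$|\langle ga,b\rangle|\le|\langle ga,y\rangle|\le\epsilon .$$
Both $a$ and $b$ have length at least $1/\sqrt2$. Normalizing them gives the required $v$ and $w$. ∎

Corollary 1.3 follows from the formula for the distance in Section 1.1.

**(4.2) Example: the exponent is optimal.** Let $k\ge7$ be odd, and let $V$ be the space of real $(k+1)\times k$ matrices. Let $SO(k+1)$ act on the left. Let $SO(3)$ act on the right through its irreducible representation in $\mathbb R^k$. The resulting group $G$ is connected and irreducible. Counting Gram matrices, we get
$$c\ge k(k+1)/2-3\ge k^2/2 .$$

Let $v$ and $w$ be unit vectors, and let $b$ be the $k\times k$ matrix of an element of $SO(3)$. The matrix $vbw^{\mathsf T}$ is singular. So the maximum of $\langle avb,w\rangle$ over $a\in SO(k+1)$ equals the sum of its singular values, which is at least its Euclidean norm. The average of $b^{\mathsf T}v^{\mathsf T}vb$ over $SO(3)$ is $I/k$. Hence the average of $\|vbw^{\mathsf T}\|^2$ is $1/k$. Therefore, for all $v$ and $w$,
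$$\max_{g\in G}\langle gv,w\rangle\ge k^{-1/2}\ge(2c)^{-1/4}.$$

**(4.3) Remark.** For an irreducible group and unit vectors $v,w$, the mean of $\langle gv,w\rangle^2$ is $1/N$, see Lemma 2.1 of [2]. So the bound for finite groups in Theorem 1.2 cannot be smaller than $N^{-1/2}$. We do not know which power of the logarithm is needed.

## 5. Applications to the Width

Now the vector $v$ is given. Following [8] and [12], we look for one random subspace that works on average for every $v$. For a compact group $G\subset U(V)$, let $\omega_s(G)$ be the infimum of the numbers $\omega$ for which some random $s$-dimensional subspace $E$ satisfies
$$\mathbf E\max_{g\in G}\|P_Egv\|^2\le\omega\|v\|^2\qquad\text{for all }v\in V .$$
We have $\omega_s(G)\le1$. This quantity is non-decreasing in $s$ and in $G$, and it does not change if we adjoin the scalars to $G$.

**(5.1) Lemma.**

1. *If $G'$ is a closed subgroup of index $p$ in $G$, then $\omega_s(G)\le p\,\omega_s(G')$.*
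2. *If $V_1$ is a block, $H_1$ is the group induced on it by its stabilizer, and $s\le\dim V_1$, then $\omega_s(G)\le\omega_s(H_1)$.*
3. *If $\dim M=\mu$, then $\omega_{s\mu}(A\otimes U(M))\le\omega_s(A)$.*
4. *If $V_a$ are orthogonal invariant subspaces and $s=\sum s_a$, then $\omega_s(G)\le\max_a\omega_{s_a}(G|_{V_a})$.*

*Proof.* For Part 1, bound the maximum over $G$ by the sum of the maxima over the cosets $G'g_i$.

For Part 2, take $E\subset V_1$. For each block $V_i$ in the orbit of $V_1$, fix $g_i\in G$ with $g_iV_i=V_1$. Let $v_i$ be the component of $v$ in $V_i$. The component of $gv$ in $V_1$ is $hg_iv_i$ for some $i$ and some $h\in H_1$. Hence
$$\max_g\|P_Egv\|^2\le\sum_i\max_{h\in H_1}\|P_Ehg_iv_i\|^2 .$$
Take expectations and use $\sum\|v_i\|^2\le\|v\|^2$.

For Part 3, use the subspace $E\otimes M$. If $v=\sum v_l\otimes e_l$ with $e_l$ orthonormal, then
$$\|P_{E\otimes M}(a\otimes b)v\|^2=\sum_l\|P_Eav_l\|^2 .$$

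For Part 4, use the direct sum of the random subspaces. ∎

The logarithm in Theorems 1.4 and 1.5 comes from the next lemma.

**(5.2) Lemma.** *Suppose that $G$ has a block system in which at least $m$ blocks have dimension at least $d$. Then for $s\le md$,*
$$\omega_s(G)\lesssim\frac1{\log\big(2\min(m,\ md/s)\big)} .$$

*Proof.* Let $i_0$ be the least non-negative integer with $2^{i_0}\ge s/d$, and let $j_0=\lfloor\log_2m\rfloor$. Then
$$j_0-i_0\ge\log_2\min(m,md/s)-2,$$
so we may assume that $j_0>i_0$. Choose $d$-dimensional subspaces $U_1,\dots,U_m$ in different blocks. For $i_0<j\le j_0$, let $E_j$ be a uniformly random $s$-dimensional subspace of
$$F_j=U_1\oplus\dots\oplus U_{2^j}.$$

For $i_0\le i\le j$, let $\epsilon_{ij}$ be the maximum of $\|P_{E_j}x\|$ over the unit vectors $x$ supported in at most $2^i$ blocks. The projection of such an $x$ onto $F_j$ lies in one of $\binom{2^j}{2^i}$ subspaces of dimension $2^id$. The unit sphere of each of these subspaces is an orbit of complexity at most $4\cdot2^id$. Moreover, $s\le2^id$ and $\log\binom{2^j}{2^i}\le2^i(j-i+1)$. Lemma 2.3, applied in $F_j$, gives
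$$\mathbf E\,\epsilon_{ij}^2\lesssim2^{i-j}(j-i+1)\lesssim2^{(i-j)/2}. \tag{5.2.1}$$

Now fix $v$ and list its block components in order of decreasing length. Let $y_{i_0}$ be the sum of the first $2^{i_0}$ of them. For $i>i_0$, let $y_i$ be the sum of those in positions $2^{i-1}+1,\dots,2^i$. Put $\alpha_i=\|y_i\|$.

Every component of $z_j=v-\sum_{i\le j}y_i$ has squared length at most $2^{1-j}\alpha_j^2$. Since $F_j$ lies in $2^j$ blocks, $\|P_{F_j}gz_j\|^2\le2\alpha_j^2$ for every $g$. Also, $gy_i$ is supported in at most $2^i$ blocks. Hence
$$\max_g\|P_{E_j}gv\|\le\sum_{i=i_0}^j\epsilon_{ij}\alpha_i+\sqrt2\,\alpha_j .$$
By (5.2.1), Minkowski's inequality and the Cauchy–Schwarz inequality,
$$\mathbf E\max_g\|P_{E_j}gv\|^2\lesssim\Big(\sum_{i=i_0}^j2^{(i-j)/4}\alpha_i\Big)^2\lesssim\sum_{i=i_0}^j2^{(i-j)/4}\alpha_i^2 .$$
The sum of the right-hand side over $j$ is $\lesssim\|v\|^2$. Choosing $j$ uniformly at random, we obtain $\omega_s(G)\lesssim1/(j_0-i_0)$. ∎

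The same bound holds with singular values in place of block lengths.

**(5.3) Lemma.** *Let $W\subset T\otimes T'$ be a space of matrices. Let $A\subset U(W)$ be a compact group whose elements are restrictions of operators $a\otimes b$ with $a$ and $b$ unitary. Suppose that $W$ contains unit vectors $z_1,\dots,z_m$ of rank at most $2$, with pairwise orthogonal row spaces and pairwise orthogonal column spaces. Then $\omega_1(A)\lesssim1/\log2m$.*

*Proof.* For a unit vector $\xi\in\mathbb C^m$, let $w=\sum\xi_lz_l$. This is a unit vector. It is also a sum of two matrices, each with at most $m$ non-zero singular values, bounded by the respective $|\xi_l|$.

Let $\sigma\in\mathbb C^m$ consist of the $m$ largest singular values of $v$. By von Neumann's trace inequality,
$$\max_{g\in A}|\langle gv,w\rangle|\le2\max_h|\langle h\sigma,\xi\rangle|,$$
where $h$ ranges over the monomial unitary matrices. Choose $\xi$ at random according to Lemma 5.2 for the monomial group, with $d=s=1$. ∎

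**(5.4) Lemma.** *Let $A\subset U(W)$ be a basic group that is not classical, and let $n=\dim W$. Then $\omega_1(A)\lesssim1/\log n$. For types (a) and (b), we have $\omega_s(A)\lesssim1/\log(2n/s)$ for all $s\le n$.*

*Proof.* Apart from the two exceptions in Part 2 of Lemma 3.4, Lemma 2.3 gives $\omega_s(A)\lesssim n^{-1/4}+s/n$, which suffices.

Let $W\subset\mathbb C^q$ be the standard representation of $\operatorname{Alt}(q)$. Then $A$ is generated by $\operatorname{Sym}(q)$ and the scalars. Lemma 5.2 gives a random $(s+1)$-dimensional subspace for the monomial group of $\mathbb C^q$. We take an $s$-dimensional subspace of its intersection with the hyperplane $W$. The bound follows, since $q/(s+1)\ge\max(1,n/2s)$.

Let $W$ have level $2$ and large rank $r$. Then $W$ is a space of $q\times q$ matrices. Up to duality, its highest weight vector is $e_1\otimes e_1$, $e_1\wedge e_2$ or $e_1\otimes e_q^*$. The Weyl group moves it to $\lfloor r/2\rfloor$ vectors involving disjoint sets of indices. By Lemma 5.3, $\omega_1(L)\lesssim1/\log r$. It remains to note that $n\le q^2$ and $[A:L]\le6$. ∎

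**(5.5) Lemma.** *Let $H$ be a primitive group on a space of dimension $d$.*

1. *If $H$ is not classical, then $\omega_1(H)\lesssim1/\log2d$.*
2. *If $H$ is classical of multiplicity $\mu$, then $\omega_1(H)\lesssim1/\log2\mu$.*
3. *If $H$ is finite, then $\omega_s(H)\lesssim1/\log(2d/s)$ for all $s\le d$.*

*Proof.* We use the notation of Section 3.5, and we may assume that $d\ge2$.

Suppose that $n_1\le d^{1/3}$, so that $H$ is not classical. For every $v$, the orbit $H'v$ lies in a linear image of the set of decomposable tensors in $\bigotimes_j\operatorname{End}(W_j)$. By Lemma 2.2,
$$\kappa(Hv)\le\log t!+\Big(2\sum_jn_j\Big)^2\lesssim d^{3/4}.$$
Lemma 2.3 gives $\omega_s(H)\lesssim d^{-1/4}+s/d$, as required.

Suppose that $n_1>d^{1/3}$. At most two factors have dimension $n_1$. So a subgroup of index at most $2$ in $H$ lies in $A_1\otimes U(M)$, where $\dim M=\mu=d/n_1$. By Lemma 5.1, it suffices to consider $A_1\otimes U(M)$.

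If $A_1$ is classical, Lemma 5.3 gives
$$\omega_1(H)\lesssim1/\log\big(2\min(n_1,\mu)\big).$$
This proves Part 2 when $\mu<n_1$, and Part 1 when $\mu\ge n_1$. If $A_1$ is not classical, Part 1 follows from Lemma 5.4 and Part 3 of Lemma 5.1.

Finally, let $H$ be finite, so that $A_1$ has type (a) or (b). Put $s'=\lceil s/\mu\rceil\le n_1$. Then $\omega_s(H)\le2\omega_{s'}(A_1)$, and
$$n_1/s'\ge\tfrac12\min(n_1,d/s)\ge\tfrac12(d/s)^{1/3}.$$
Lemma 5.4 gives Part 3. ∎

Before proving the theorems, we explain how to return to real spaces. Let $V$ be real, and let $E\subset V_{\mathbb C}$ have complex dimension $s$. The real quadratic form $\|\operatorname{Re}z\|^2-\|\operatorname{Im}z\|^2$ on $E$ changes sign under $z\mapsto iz$. So it is non-negative on some real subspace $E'$ of real dimension $s$.

For $z\in E'$ we have $\|z\|\le\sqrt2\,\|\operatorname{Re}z\|$. Hence $F=\operatorname{Re}E'$ has dimension $s$. For real $x$ we have $|\langle x,\operatorname{Re}z\rangle|\le|\langle x,z\rangle|$, and therefore
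$$\|P_Fx\|\le\sqrt2\,\|P_Ex\| .$$
By Remark 2.4, complexification does not decrease the cohomogeneity. Thus it suffices to bound $\omega_s$ for unitary groups.

*Proof of Theorem 1.4.* Take a block system with the largest number $m$ of blocks. Let $b_i$ be the multiplicity of $V_i$ if this block is classical, and let $b_i=\dim V_i$ otherwise. Put $b=\max b_i$. By Lemmas 5.2, 5.1 and 5.5,
$$\omega_1(G)\lesssim\min\Big(\frac1{\log2m},\ \frac1{\log2b}\Big).$$
Let $I$ be the set of classical blocks of size greater than $b$. Every other block has dimension at most $b^2$. Lemma 3.6 gives
$$c\le2mb^2+5m^2b^2 .$$
Hence $\log2c\lesssim\log2m+\log2b$, and so $\omega_1(G)\lesssim1/\log2c$. ∎

*Proof of Theorem 1.5.* Put $R=N/s$. We show that $\omega_s(G)\lesssim1/\log2R$, and we may assume that $R\ge4$.

First, let $G$ be irreducible. Take a block system with the largest number $m$ of blocks, each of dimension $d=N/m$. If $m\ge\sqrt R$, apply Lemma 5.2. Otherwise $d/s\ge\sqrt R$, and we apply Part 2 of Lemma 5.1 and Part 3 of Lemma 5.5.

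In general, split $V$ into irreducible summands of dimensions $N_a$. Suppose that the summands with $N_a\ge\sqrt R$ have total dimension at least $N/2$. For these summands, put $s_a=\lceil2N_a/R\rceil$. Then $s_a\le N_a$, $\sum s_a\ge s$ and $N_a/s_a\gtrsim\sqrt R$. The bound follows from the irreducible case and Part 4 of Lemma 5.1.

In the remaining case, there are $m\ge N/(2\sqrt R)$ summands, and they form a block system. Since $m/s\ge\sqrt R/2$, Lemma 5.2 with $d=1$ completes the proof. ∎

**(5.6) Example: signed permutations.** The following example, of the kind used in [8] and [12], shows that the last two theorems are sharp. Let $G$ be the group of signed permutations of $\mathbb R^N$, so that $c=N$. Let $v$ have coordinates $v_i=1/\sqrt{\max(i,s)}$. Then $\|v\|^2\le1+\log(N/s)$.

Let $E$ be any $s$-dimensional subspace. A vertex of the polytope $E\cap[-1,1]^N$ has at least $s$ coordinates equal to $\pm1$. Normalize it to a unit vector $w$, and let $w_1^*\ge\dots\ge w_N^*$ be the absolute values of its coordinates. Then $w_i^*\le v_i$ for all $i$, and so
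$$\max_{g\in G}\|P_Egv\|\ge\sum_iv_iw_i^*\ge\sum_i(w_i^*)^2=1 .$$
For the unit vector $v/\|v\|$, the maximum is therefore at least $\big(1+\log(N/s)\big)^{-1/2}$.
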